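\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\MT}{MT}

\newcommand{\iso}{\xrightarrow{\sim}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}_F}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
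\newcommand{\F}{\mathbb{F}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Vb}{\mathbb{V}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}

\title[Steinberg representations and mixed Tate representations]{Generalised Steinberg representations and mixed Tate Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite extension of $\Q_p$ and $G=\GL_n(F)$ with $n<[F(\mu_p):F]$.
We determine the first non-zero extension group between any two generalised Steinberg representations of $G$ modulo $p$, and the cohomology of the Steinberg representation in all degrees.
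We prove that the Galois action on the $\Z/p^r$-cohomology complex of Drinfeld's space identifies a Yoneda algebra of generalised Steinberg representations with the algebra whose modules are the mixed Tate Galois representations with $n$ consecutive weights.
This gives a correspondence, integral and compatible with deformations, between these Galois representations and higher $\Lc$-invariants of $G$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an extension of $\Q_p$ of degree $d$, with absolute Galois group $\Gal$ and cyclotomic character $\varepsilon$, and let $G=\GL_n(F)$.
Hauseux, Schmidt and Sorensen (\cite{HSS}) showed that the generalised Steinberg functor preserves first extension groups and deformations.
In particular, a generalised Steinberg representation of $G$ has no more deformations than a character.
The Galois representations which should correspond to it in the $p$-adic Langlands programme are the successive extensions of $1,\varepsilon^{-1},\dots,\varepsilon^{1-n}$, and these depend on $dn(n-1)/2$ parameters.
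The parameters are expected to lie in the higher extensions between \emph{different} generalised Steinberg representations, and to be matched with the Galois side by the cohomology of Drinfeld's space $\Omega \subset \Pb^{n-1}$.
The aim of this article is to prove this with $p$-power torsion coefficients.

With complex or $\ell$-adic coefficients, the extension groups were computed by Dat and Orlik (\cite{Dat,Or}), and Dat recovered the monodromy operator from the cohomology complex of $\Omega$.
For locally analytic representations in characteristic $0$, the theory starts with Breuil for $\GL_2(\Q_p)$ and Schraen for $\GL_3(\Q_p)$ (\cite{Br,Sch}).
Qian (\cite{Qi}) recently treated $\GL_n(F)$ and found a universal filtered $(\varphi,N)$-module in the de Rham complex of $\Omega$.
Modulo $p$, Colmez, Dospinescu, Hauseux and Nizio\l{} (\cite{CDHN}) computed $\Ext^1$ and the groups $H^i_c(\Omega)$, and Heyer (\cite{He2}) computed derived Jacquet modules and higher extensions between many induced representations.
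Passing to generalised Steinberg representations in higher degree requires the cohomology of $G$ modulo $p$ together with its relation to Galois cohomology.

\subsection*{Results}

Put $e=[F(\mu_p):F]$ and assume $2 \leq n<e$.
If $F$ is unramified this means $p>n+1$, but the ramification of $F$ can be arbitrarily large.
Let $\St_I$ be the generalised Steinberg representation attached to $I \subseteq \{1,\dots,n-1\}$ and put $v_i=\St_{\{1,\dots,i\}}$, so that $v_0=\St$ and $v_{n-1}=\one$.
Define integers $u_m$ by
\begin{equation} \label{um}
\sum_{m \geq 0} u_m z^m = \frac{1-z}{1-(d+2)z+z^2}.
\end{equation}

Over $\F_p$, we prove that $\Ext^i_G(\St_I,\St_J)$ vanishes for $i<|I \setminus J|+|J \setminus I|$, and that in this degree it has dimension $\prod_c u_{|c|}$, where $c$ runs over the maximal intervals of $I \setminus J$ (Theorem \ref{theo:Ext}).
We give a closed formula for $\Ext^i_G(\one,\St)$ in all degrees (Theorem \ref{theo:St}).

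Our main result is Theorem \ref{theo:main}.
Let $R=\Z/p^r$ and let $\Lambda_n$ be the quotient of $R[\![\Gal]\!]$ whose finite modules are those with an increasing filtration on whose graded pieces $\Gal$ acts by $1,\varepsilon^{-1},\dots,\varepsilon^{1-n}$, in this order.
Then \emph{the Galois action induces an isomorphism of algebras}
\begin{equation*}
\Lambda_n \iso \End_{D(G)}\bigl(\RG_c(\Omega,R)\bigr) \simeq \bigoplus_{0 \leq i \leq j \leq n-1} \Ext_G^{j-i}(v_j,v_i).
\end{equation*}
Thus mixed Tate Galois representations are the same thing as modules over this Yoneda algebra.
We deduce a bijection between $n$-dimensional mixed Tate representations and higher $\Lc$-invariants over finite coefficient rings (Corollary \ref{coro:def}), a complex of representations of $G$ which determines a given maximally non-split Galois representation (Corollary \ref{coro:Pi}), and a compatibility with the cohomology of varieties uniformised by $\Omega$ (Corollary \ref{coro:global}).
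We do not treat $n \geq e$, nor groups other than $\GL_n$.

The proof has two parts.
In §§~\ref{sec:six}--\ref{sec:chern} we show that the cohomology of $G$ is freely generated by the Künneth components of Chern classes along $H^1(F,-)$.
For $F$ unramified, Dotto and Le Hung (\cite{DL}) computed the cohomology of $\GL_n(\Oc_F)$ by Lazard's method.
We transpose instead to the Fargues--Fontaine curve the stratifications used for Riemann surfaces by Atiyah and Bott (\cite{AB}) and by Bifet, Ghione and Letizia (\cite{BGL}).
In §§~\ref{sec:drinfeld}--\ref{sec:main} we compute the equivariant cohomology of the cone over $\Omega$ relative to a rational point.
This part is guided by the link between homological stability and Steinberg homology for discrete fields (\cite{GKRW}).

\subsection*{Notations}

We write $G_m=\GL_m(F)$ and embed $G_{m-1}$ in $G_m$ as the lower right block, which fixes the first basis vector $b$.
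Put $\Delta=\{1,\dots,n-1\}$.
For $I \subseteq \Delta$, let $P_I$ be the stabiliser of the subspaces $F^a \subset F^n$ with $a \notin I$, and put $i_I=C^\infty(G/P_I,R)$ and $\St_I=i_I/\sum_{K \supsetneq I} i_K$.
This is a free $R$-module, and there is a resolution (\cite{SS,CDHN})
\begin{equation} \label{tits}
0 \to i_\Delta \to \dots \to \bigoplus_{K \supset I,\ |K \setminus I|=1} i_K \to i_I \to \St_I \to 0.
\end{equation}
For $a \in J$ it yields an exact sequence
\begin{equation} \label{ses}
0 \to \St_J \to \Ind_{P_{\Delta \setminus \{a\}}}^G(\St_{J_1} \boxtimes \St_{J_2}) \to \St_{J \setminus \{a\}} \to 0,
\end{equation}
where $J_1$ and $J_2$ are the parts of $J \setminus \{a\}$ belonging to $G_a$ and $G_{n-a}$.

Extensions and cohomology are computed in the derived category $D(G)$ of smooth $R$-representations.
The action on the building shows that the cohomology of a reductive $p$-adic group with finite coefficients is finite in each degree, and that the Künneth formula holds over $\F_p$.
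Inflation along a unipotent radical does not change cohomology (\cite[Example 3.4.24]{He1}).

We fix $\gamma \in \Gal$ such that $\varepsilon(\gamma)$ has order $e$ modulo $p$.
The \emph{weight $i$ part} of a finite $R[\Gal]$-module is the summand on which $\gamma-\varepsilon(\gamma)^{-i}$ is nilpotent.
The weights $0,\dots,n$ are distinct.
Let $\eta : F^\times \to \F_p^\times$ be the reduction of $x \mapsto N_{F/\Q_p}(x)|N_{F/\Q_p}(x)|_p$.
It has order $e$ by class field theory.
Finally, put $\Theta_a=H^1(F,\F_p(a))^\vee$ and $h_a=\dim \Theta_a$.
We have $h_1=d+1$ and $h_a=d$ for $2 \leq a<e$, so \eqref{um} gives $u_0=1$ and $u_m=\sum_{a=1}^m h_a u_{m-a}$ for $1 \leq m<e$.

\section{Mixed Tate representations}

Here $R=\Z/p^r$ and $M^\vee=\Hom_R(M,R)$.
Let $\MT_n$ be the category of finite continuous $R[\Gal]$-modules $M$ with a filtration $0=M_{-1} \subseteq M_0 \subseteq \dots \subseteq M_{n-1}=M$ such that $\Gal$ acts on $\gr_i M$ by $\varepsilon^{-i}$.
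The filtration is unique, the functors $\gr_i$ are exact, and $\MT_n$ is stable under subquotients and finite sums.
Let $\Lambda_n$ be the quotient of $R[\![\Gal]\!]$ by the intersection of the annihilators of its objects.

Put $T_i(M)=H^1(F,(M/M_i)^\vee(-i))^\vee$.
The corresponding $H^0$ is zero, and by Tate duality the corresponding $H^2$ is dual to $(\gr_{i+1}M)(i+1)$.
Hence $T_i$ is exact.
The extension of $M/M_i$ by $\gr_i M$ gives a natural map
\begin{equation*}
\partial_i : T_i(M) \to (\gr_i M)(i).
\end{equation*}

\begin{lemm} \label{lemm:MT}
For $0 \leq j \leq n-1$, the functor $M \mapsto (\gr_j M)(j)$ is represented by an object $Q_j$ of $\MT_n$, and $\gr_i Q_j$ is free of rank $u_{j-i}$ for $i \leq j$ and zero for $i>j$.
The finite $\Lambda_n$-modules are the objects of $\MT_n$, and $\Lambda_n \simeq \bigoplus_j Q_j$.
If $R=\F_p$, $\gr_j M \neq 0$ for all $j$, and all the maps $\partial_i$ of $M$ are injective, then $M$ is a faithful $\Lambda_n$-module.
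\end{lemm}

\begin{proof}
Start from $R(-j)$ and add the weights $i=j-1,\dots,0$ one at a time.
Let $Q$ be the module already built, with free graded pieces in weights $>i$.
By exactness, $T_i(Q)$ is free of rank $\sum_a h_a u_{j-i-a}=u_{j-i}$, and $T_i(Q \otimes N)=T_i(Q) \otimes N$ for a finite $R$-module $N$.
So the extensions of $Q$ by $N(-i)$ are classified by $\partial_i \in \Hom_R(T_i(Q),N)$, and they have no automorphisms.
Take $N=T_i(Q)$ and $\partial_i=\mathrm{id}$.
Every map $Q \to M/M_i$ lifts uniquely to a map from this extension to $M/M_{i-1}$.
The final module $Q_j$ therefore represents the stated functor.

The $Q_j$ are the projective covers of the simple objects $\F_p(-j)$.
Hence $\Lambda_n$ acts faithfully on their sum, lies in $\MT_n$, and is a projective generator.
As $\Hom(\Lambda_n,\F_p(-j))$ is a line, each $Q_j$ occurs in it once.
For the last assertion, take a non-zero map $Q_j \to M$.
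If it is injective in weights $>i$, then the composite $(\gr_i Q_j)(i)=T_i(Q_j) \to T_i(M) \to (\gr_i M)(i)$ is injective.
So every $Q_j$ embeds in $M$.
\end{proof}

\section{Six functors} \label{sec:six}

Until the end of §~\ref{sec:chern} the coefficients are $\F_p$.
Let $C$ be the tilt of the completion of $\bar F$, $\varpi \in C$ a pseudo-uniformiser, and $*=\Spd C$.
Stacks are small v-stacks over $*$ (\cite{Sc}).
Our open and closed substacks are always determined by their points of rank one.

Let $\Dc(S)$ be Mann's category of solid almost $\Oc^+_S/\varpi$-modules with Frobenius.
We use the following results of Mann (\cite[§~1.2]{Ma}) and Hansen and Mann (\cite{HM}).
The formal properties of smoothness are also in \cite{HeM}.
\begin{enumerate}
\item $\Dc$ satisfies v-descent and carries six functors, with base change and the projection formula.
They commute with forgetting the Frobenius.
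The functor $f_!$ exists if $f$ is \emph{bdcs}, that is, locally compactifiable, representable in locally spatial diamonds and $p$-bounded.
The last condition is v-local on the target, is stable under composition, and holds for quasi-pro-étale maps and for maps of rigid varieties.
More generally, $f_!$ exists if $f$ becomes bdcs on a cover of its source with universal codescent, such as a smooth cover or a torsor under a $p$-adic Lie group.
We have $f_!=f_*$ if $f$ is proper and bdcs, or if $f$ is $BK \to *$ with $K$ a compact torsion-free $p$-adic Lie group.
\item Overconvergent complexes of étale $\F_p$-sheaves embed fully faithfully in $\Dc(S)$, and the embedding is an equivalence on dualisable objects.
For $S=BH$, with $H$ a $p$-adic Lie group, they form $D(H)$.
\item Call $f$ \emph{smooth of dimension $\delta$} if $f^!=\omega_f \otimes f^*$ after any base change, with $\omega_f[-\delta]$ a local system of rank one compatible with base change.
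We call this local system the \emph{orientation} of $f$.
Smoothness is v-local on the target and smooth-local on the source.
A smooth map of adic spaces over $\Q_p$ of relative dimension $m$ has $\omega_f=\F_p(m)[2m]$.
\item For a $p$-adic Lie group $H$, the stack $BH$ is smooth of dimension $\dim_{\Q_p} H$, and its orientation is the duality character.
If $H$ is algebraic over $F$, this character is $\eta^{\pm 1} \circ \det \circ \mathrm{Ad}$, for a fixed sign (\cite{Ko,KS}).
\end{enumerate}

The embedding in (2) commutes with $f_!$ if $f$ is an open or closed immersion, or a fibration in locally profinite sets.
Indeed, over a strictly totally disconnected base such a map is an increasing open union of limits of finite disjoint unions of open and closed subspaces, and both sides turn these into the same colimits.
In particular the excision triangles hold.

We call a smooth map $f$ \emph{acyclic} if $f_!\omega_f \to \one$ is an isomorphism.
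Then $f^*$ is fully faithful.
Affine spaces over an untilt are acyclic.
Vector bundles over an untilt satisfy the projective bundle formula, so they have Chern classes with the usual properties, and the Thom class restricts to the top Chern class.

\begin{lemm} \label{lemm:gysin}
Let $S$ be smooth, $L$ a local system on $S$, and $Z \subseteq S$ closed.
Suppose that $Z$ is the disjoint union of smooth locally closed substacks $Z_1,Z_2,\dots$ such that each $(S \setminus Z) \cup Z_1 \cup \dots \cup Z_j$ is open.
Then $\RG_Z(S,L)$ has a complete filtration with graded pieces $\RG(Z_j,L \otimes \omega_{Z_j} \otimes \omega_S^{-1})$.
In particular, if all the $Z_j$ have codimension $\geq \delta$, then $H^i_Z(S,L)=0$ for $i<\delta$.
\end{lemm}

\begin{proof}
For the inclusion $\iota$ of $Z_j$ we have $\iota^!\omega_S=\omega_{Z_j}$, and $\iota^!$ commutes with tensoring by dualisable objects.
Now use excision.
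\end{proof}

\section{Banach--Colmez spaces}

Let $X_S$ be the Fargues--Fontaine curve of $F$ over $S$, and let $\infty$ be the divisor given by our untilt of $C$.
We refer to \cite[Chapter II]{FS} for its vector bundles.
For such a bundle $E$, the sheaf of sections $\BC(E)$ is representable in locally spatial diamonds and partially proper over $S$.
We write $\Tc(E)$ for the stack over $S$ of extensions of $\Oc$ by $E$.

\begin{prop} \label{prop:O2}
For $F=\Q_p$, the map $f : V=\BC(\Oc(2)) \to *$ is smooth of dimension $3$ and acyclic.
\end{prop}

\begin{proof}
The group $\Db=\BC(\Oc(1))$ is the perfectoid open disc, with coordinate $T$ and group law the multiplication of $1+T$.
Choose $\zeta_1,\zeta_2 \in \Db(C)=1+\mathfrak{m}_C$ linearly independent over $\Q_p$.
They have distinct zeros, and their Koszul complex gives $V=\Db^2/\Q_p$, where $\Q_p$ is generated by $(\zeta_1,\zeta_2)$.
Evaluation at the two zeros makes $V$ a $\Q_p$-torsor over a product of two affine lines, so $f$ is bdcs.

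We first show that $f_!\one[3]$ is invertible, and for this we may forget the Frobenius.
Put $A=\Oc_C/\varpi$.
Excision in the perfected projective line gives, as almost modules,
\begin{equation*}
\RG_c(\Db)=\bigl(A[T^{-1/p^\infty}]/A\bigr)[-1].
\end{equation*}
Put $T_j=T^{1/p^j}$.
Send $g \in A[T_j^{-1}]$ to the function $y \mapsto \mathrm{res}\bigl(g\,(1+T_j)^{p^jy-1}\,dT_j\bigr)$ on $p^{-j}\Z_p$, extended by zero.
These maps are compatible as $j$ varies, and by Mahler's theorem they identify $H^1_c(\Db)$ with $C_c^\infty(\Q_p,A)$.
Residues are invariant under translation by $\zeta \in \Db(C)$, so this translation acts as multiplication by $y \mapsto \zeta^{-y}$.

Hence $\RG_c(\Db^2)=C_c^\infty(\Q_p^2,A)[-2]$, and $x \in \Q_p$ acts as multiplication by $\psi^{x}$, where $\psi(y_1,y_2)=\zeta_1^{-y_1}\zeta_2^{-y_2}$.
Compactly supported cohomology on $B\Q_p$ is the colimit of $\RG(p^{-j}\Z_p,-)$ along corestriction, and this is the fibre of multiplication by $(\psi-1)^{1/p^j}$.
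On a compact subset of $\Q_p^2 \setminus \{0\}$ the function $\psi-1$ does not vanish, so the valuation of $(\psi-1)^{1/p^j}$ tends to $0$ uniformly.
Thus $C_c^\infty(\Q_p^2 \setminus \{0\},A)$ contributes an almost zero complex.
The quotient $A$, on which the action is trivial, contributes $A[-1]$.
So $f_!\one \simeq A[-3]$, and therefore $f_!\one \simeq \one[-3]$ in $\Dc(*)$.

Next we lift a generator of $H^3_c(V)=\Hom(\one,f_!\one[3]) \simeq \F_p$ to $H^3_{\{0\}}(V)$.
For $U \subseteq V$ open, $H^3_c(U)$ is the cohomology of an étale sheaf on a product of two projective lines, so it commutes with increasing unions in $U$.
Let $\phi$ be multiplication by $p^{p-1}$, which acts trivially on $H^3_c(V)$.
Let $B$ be the image in $V$ of the closure of a closed bidisc centred at $0$.
Then $B$ is proper, $\phi B$ lies in its interior, and the $\phi^jB$, $j \in \Z$, have union $V$ and intersection $\{0\}$.
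It follows that $H^3_c(V)=\varinjlim_j H^3_{\phi^{-j}B}(V)$.
Enlarging $B$, represent the generator by $\alpha \in H^3_B(V)$.
The classes $\alpha$ and $\phi_*\alpha$ agree in $H^3_{\phi^{-a}B}(V)$ for some $a \geq 0$.
So the images of $\phi_*^j\alpha$ in $H^3_{\phi^{j-a}B}(V)$ form a compatible system.
It lifts to a class $c$ in the cohomology of $\RG_{\{0\}}(V)=\mathrm{R}\varprojlim_j \RG_{\phi^jB}(V)$.

Take the isomorphism $f_!\one[3] \to \one$ as a trace.
Take the pullback of $c$ along $(x,y) \mapsto x-y$ as a cycle class of the diagonal in $V \times V$.
Pushing it forward along either projection and applying the trace gives an automorphism of $\one$.
Up to automorphisms, these are the two triangle identities for an adjunction between the kernels of $f_!$ and $f^*[3]$ (see \cite[§~3]{Za}).
So $f$ is smooth with $\omega_f=\one[3]$, and it is acyclic.
\end{proof}

\begin{prop} \label{prop:BC}
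Let $E$ be a vector bundle of rank $m$ and degree $k$ on $X_S$.
\begin{enumerate}
\item There is an integer $c_m \geq 0$, depending only on $m$ and $F$, such that if all the slopes of $E$ are $\geq c_m$, then $\BC(E) \to S$ is smooth of dimension $2k-dm$ and acyclic.
\item The map $\Tc(E) \to S$ is smooth of dimension $dm-2k$ and acyclic.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Pushing forward to the curve of $\Q_p$ preserves $\BC(E)$ and the degree, multiplies the rank by $d$ and divides the slopes by $d$.
So we may assume $F=\Q_p$.
At a geometric point, every bundle is trivial away from $\infty$, and there are finitely many stable bundles of rank $\leq m$ up to twist.
Hence for $c_m$ large, each geometric fibre of $E$ contains $\Oc(2)^m$ with cokernel supported at $\infty$.

The chains of $k-2m$ successive subsheaves of $E$ of colength one at $\infty$ form a tower of projective bundles over $S$.
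The locus where the last one is semistable is open and surjects onto $S$, so it is a v-cover.
Thus v-locally $\BC(E)$ is a $\BC(\Oc(2))^m$-torsor over a tower of $k-2m$ affine line bundles, and we apply Proposition \ref{prop:O2}.

(2) Locally on $S$, take $a$ large.
Then $\BC(E(a\infty)/E) \to \Tc(E)$ is a torsor under $\BC(E(a\infty))$, since $H^1$ of a bundle with positive slopes vanishes v-locally.
Its source is a tower of $am$ affine line bundles over $S$, so we conclude by (1).
\end{proof}

\section{Divisors}

Let $\Div^\ell=(\BC(\Oc(\ell)) \setminus \{0\})/F^\times$ be the space of effective divisors of degree $\ell$, and put $\Sigma=\Div^1$.
It is proper over $*$, and it is the quotient v-sheaf $\Sigma^\ell/\mathfrak{S}_\ell$ (\cite[§§~II.2, VI.1]{FS}).

\begin{lemm} \label{lemm:Div}
The map $f : \Div^\ell \to *$ is smooth of dimension $2\ell$, and $f_!=f_*$.
\end{lemm}

\begin{proof}
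For $\ell \geq c_1$, smoothness follows from Proposition \ref{prop:BC}.
In general, take $a \geq c_1$ and let $W \subset \Div^\ell \times \Div^a$ be the open locus of disjoint divisors.
The addition $W \to \Div^{\ell+a}$ is étale, because its pullback to $\Sigma^{\ell+a}$ is a disjoint union of open immersions, indexed by the subsets of cardinality $\ell$.
So $W$ is smooth of dimension $2\ell+2a$, and it is a smooth cover of $\Div^\ell$ of relative dimension $2a$.

Write $F^\times=K \times K'$ with $K \simeq \Z_p^d$ and $K'$ discrete.
Then $\Div^\ell \to BK$ is proper, and it is bdcs since its fibre is étale locally $\BC(\Oc(\ell))$.
Hence $f_!=f_*$.
\end{proof}

So local systems on $\Div^\ell$ have finite cohomology, and satisfy Poincaré duality and the Künneth formula for products with any stack.

The fundamental group of $\Sigma$ is $\Gal$ (\cite{We}).
Hence $H^i(F,\F_p(a)) \to H^i(\Sigma,\F_p(a))$ is bijective for $i \leq 1$ and injective for $i=2$.
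The case $a=1$ forces $\omega_\Sigma=\F_p(1)[2]$.
Comparing Poincaré duality with Tate duality, we get
\begin{equation*}
\RG(F,\F_p(a)) \iso \RG(\Sigma,\F_p(a)).
\end{equation*}
The next lemma is a form of Deligne's symmetric Künneth formula.

\begin{lemm} \label{lemm:sym}
Let $2 \leq m<e$ and let $L_\ell$ be the local system on $\Div^\ell$ obtained from $\F_p(m)^{\boxtimes \ell}$ by descent.
Then $\RG(\Div^\ell,L_\ell) \simeq \bigwedge^\ell \Theta_m^\vee[-\ell]$, and pullback to $\Sigma^\ell$ is injective on cohomology.
\end{lemm}

\begin{proof}
For an $\mathfrak{S}_\ell$-set $Y$, the set $Y/\mathfrak{S}_\ell$ is the homotopy colimit of $\mathfrak{S}_\ell/H \mapsto Y^H$ over the orbit category.
Indeed, each component of the category of orbits over $Y$ has a final object.
The same then holds for sheaves.
For $Y=\Sigma^\ell$, each $Y^H$ is a power of $\Sigma$.
By the Künneth formula we may therefore replace $\Sigma$ by the nerve of $\Gal$.
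This shows that $\RG(\Div^\ell,L_\ell)$ is computed by the cosimplicial vector space $((\mathrm{C}^\bullet)^{\otimes \ell})^{\mathfrak{S}_\ell}$, where $\mathrm{C}^\bullet$ consists of the continuous cochains of $\Gal$ with values in $\F_p(m)$.

The cohomology of $\mathrm{C}^\bullet$ is $\Theta_m^\vee$, in degree $1$, and this determines $\mathrm{C}^\bullet$ up to cosimplicial homotopy.
Both assertions are now dual to the décalage isomorphism $\mathrm{LSym}^\ell(\Theta_m[1]) \simeq \bigwedge^\ell \Theta_m[\ell]$, which is compatible with the maps from the tensor power (\cite[I.4.3.2.1]{Il}).
\end{proof}

Let $E$ be a bundle of rank $m$ on $X_S$ and $D$ the universal divisor.
We write $E|_D$ for the sheaf of sections of $E$ along $D$.
It is locally spatial and partially proper over $\Div^\ell \times S$ (\cite[§~VI.1]{FS}).
Over $\Sigma^\ell \times S$ it is a successive extension of $\ell$ vector bundles of rank $m$ over untilts.
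So it is smooth of dimension $2m\ell$, and its orientation becomes $\F_p(m)^{\boxtimes \ell}$ over $\Sigma^\ell \times S$.
Since $\Sigma$ is connected, the descent datum is determined on the diagonal, where it is trivial.
The orientation is therefore $L_\ell$.

\section{Harder--Narasimhan strata}

Let $\Bun_m^k$ be the stack of bundles of rank $m$ and degree $k$.
Its semistable locus $\Bun_m^{k,\mathrm{ss}}$ is the classifying stack of an inner form of $G_m$, which is $G_m$ if $m \mid k$.
We use the description of the Harder--Narasimhan strata in \cite[Theorem II.2.19 and Chapter III]{FS}.
For $c \in \Z$, we write $\eta^c$ for the local system on $\Bun_m^k$ pulled back by the determinant from $\Bun_1^k=BF^\times$.

\begin{lemm} \label{lemm:Bun}
The stack $\Bun_m^k$ is connected and smooth of dimension $dm^2$, with trivial orientation.
The stratum whose graded pieces have ranks $n_i$ and degrees $k_i$, in order of decreasing slope, is smooth and acyclic over $\prod_i \Bun_{n_i}^{k_i,\mathrm{ss}}$.
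Its codimension is
\begin{equation} \label{codim}
\sum_{i<j} \bigl(dn_in_j+2(n_jk_i-n_ik_j)\bigr).
\end{equation}
Its orientation is $\boxtimes_i \eta^{\pm(n_{>i}-n_{<i})}$ for a fixed sign, where $n_{>i}=\sum_{j>i}n_j$ and $n_{<i}=\sum_{j<i}n_j$.
\end{lemm}

\begin{proof}
Let $Y$ classify the chains of $k-am$ successive enlargements of $\Oc(a)^m$ of colength one at $\infty$.
It is a tower of projective bundles over $*$, and $[Y/G_m]$ is open in a tower of the same relative dimension over $\Bun_m^k$.
As $a$ varies, these stacks cover $\Bun_m^k$.
This gives smoothness and the dimension.

A stratum is obtained from $\prod_i \Bun_{n_i}^{k_i,\mathrm{ss}}$ by successively forming stacks of extensions.
So Proposition \ref{prop:BC} gives its smoothness, its acyclicity and \eqref{codim}.
By Lemma \ref{lemm:gysin}, restriction to the semistable locus does not change the $H^0$ of a local system.
Hence $\Bun_m^k$ is connected, and a local system of rank one on it is determined by this restriction.
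The orientation of $BG_m$ is trivial, hence so is that of $\Bun_m^0$.
The other degrees follow, because modifications of length one at $\infty$ form a projective bundle over both $\Bun_m^k$ and $\Bun_m^{k+1}$.

We claim that the orientation of $\Tc(E) \to S$ along the zero section is $\eta^{\pm 1}(\det E)$, for a fixed sign.
Both sides are multiplicative in direct sums.
For a line bundle, neither side changes on twisting by $\Oc(\infty)$, and in degree $0$ we have $\Tc(\Oc)=BF$, where the claim is (4) of §~\ref{sec:six} for $F \rtimes F^\times$.
In general, adding a line bundle reduces us to the universal bundle of degree $0$.
Then it suffices to compare two characters of a general linear group, and they agree on the diagonal torus.

Local systems on a stratum come from $\prod_i \Bun_{n_i}^{k_i,\mathrm{ss}}$, since the fibres are classifying stacks of connected groups.
We conclude by applying the claim to $\bigoplus_{i<j} E_i \otimes E_j^\vee$, where the $E_i$ are the graded pieces.
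\end{proof}

\begin{prop} \label{prop:ss}
Assume $m+|c| \leq e$.
Then $\RG(\Bun_m^k,\eta^c) \iso \RG(\Bun_m^{k,\mathrm{ss}},\eta^c)$, and both sides vanish if $c \neq 0$.
\end{prop}

\begin{proof}
Let $c \neq 0$, and suppose that $i$ is minimal such that $H^i(\Bun_m^k,\eta^c) \neq 0$ for some $k$.
The modifications $E \subset E^+$ of length one at a variable point form a projective bundle over both $\Sigma \times \Bun_m^k$ and $\Sigma \times \Bun_m^{k+1}$.
We compute its $H^i$ with coefficients in $\eta^c(\det E)$ in both ways.
The first gives $H^i(\Bun_m^k,\eta^c)$.
The second gives $H^0(\Sigma,L) \otimes H^i(\Bun_m^{k+1},\eta^c)$, where $L$ is attached to $\eta^{\pm c}$ by the $F^\times$-torsor $\BC(\Oc(1)) \setminus \{0\}$.
This torsor is connected, so $H^0(\Sigma,L)=0$, a contradiction.

For the first assertion we argue by induction on $m$.
By Lemmas \ref{lemm:gysin} and \ref{lemm:Bun}, an unstable stratum contributes a shift of
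\begin{equation*}
\bigotimes_i \RG(\Bun_{n_i}^{k_i,\mathrm{ss}},\eta^{a_i}), \qquad a_i=c \pm (n_{>i}-n_{<i}).
\end{equation*}
We have $n_i+|a_i| \leq e$, and the first and last $a_i$ are different.
So one of the factors vanishes.
\end{proof}

\section{Chern classes} \label{sec:chern}

On $\Sigma \times \Bun_m^k$ we have the vector bundle $E|_x$, where $x$ is the variable point of $\Sigma$.
The component of its $j$-th Chern class in $H^1(\Sigma,\F_p(j)) \otimes H^{2j-1}(\Bun_m^k)$ is a map
\begin{equation*}
\theta_j : \Theta_j \to H^{2j-1}(\Bun_m^k).
\end{equation*}

For $m \geq 2$ and $c \in \Z$, let $\Xc_{k,c}$ classify the pairs $(E,\sigma)$ where $E$ has rank $m$, degree $k$ and all its slopes $\geq c$, and $\sigma$ is a section of $E$.
Let $\Xc_{k,c}^\circ$ be the open substack on which $\sigma$ vanishes nowhere.

\begin{lemm} \label{lemm:open}
The stack $\Xc_{k,c}^\circ$ is smooth of dimension $dm(m-1)+2k$.
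Fix $c \geq 0$ and $N$.
For $k$ large, the map $\Xc_{k,c}^\circ \to \Bun_{m-1}^k$, $(E,\sigma) \mapsto E'=E/\sigma\Oc$, induces an isomorphism on $H^i$ for $i \leq N$.
\end{lemm}

\begin{proof}
The stack $\Xc_{k,c}^\circ$ is open in $\Tc=\Tc(E'^\vee)$, which is smooth of the stated dimension and acyclic over $\Bun_{m-1}^k$.
Let $\Tc' \subseteq \Tc$ be the open substack where the slopes of $E'$ are $\geq 2c$.
By \eqref{codim}, its complement has smooth strata whose codimensions tend to infinity with $k$, and this remains true inside $\Xc_{k,c}^\circ$.
By Lemma \ref{lemm:gysin}, it suffices to prove the same for $\Tc' \setminus \Xc_{k,c}^\circ$.

At a point of the latter, let $Q$ be the last Harder--Narasimhan quotient of $E$, of rank $q$ and slope $<c$.
It is not a quotient of $E'$, so the image of $\sigma$ in $Q$ is non-zero.
Let $\Oc(D)$ be its saturation.
As $Q/\Oc(D)$ is a quotient of $E'$, we get $cq>\deg Q \geq 2c(q-1)$.
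Hence $q=1$ and $Q=\Oc(D)$, with $\ell=\deg D<c$.

On the locus where $\ell$ is constant, the quotient $Q$ exists in families (\cite[Theorem 7.4.9]{KL}), and $E$ is the fibre product of $E'$ and $\Oc(D)$ over $\Oc(D)|_D$.
Conversely, any surjection $E' \to \Oc(D)|_D$ gives a point of this locus, because its kernel contains $E'(-D)$ and so has slopes $>\ell$.
The locus is therefore open in $(E'^\vee(D))|_D$ over $\Div^\ell \times \Bun_{m-1}^k$.
It is smooth of dimension $d(m-1)^2+2m\ell$, which is bounded independently of $k$.
\end{proof}

\begin{prop} \label{prop:chern}
For $1 \leq m<e$, the maps $\theta_j$ induce isomorphisms
\begin{equation*}
\textstyle\bigwedge^\bullet(\Theta_1 \oplus \dots \oplus \Theta_m) \iso H^\bullet(\Bun_m^k), \qquad \bigwedge^\bullet(\Theta_1 \oplus \dots \oplus \Theta_m) \iso H^\bullet(G_m,\F_p),
\end{equation*}
with $\Theta_j$ in degree $2j-1$.
Restriction to $G_{m-1}$ is the quotient by the ideal generated by $\Theta_m$.
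\end{prop}

\begin{proof}
By Proposition \ref{prop:ss} and the Whitney formula, it suffices to prove the first isomorphism.
The classes $\theta_j(y)$ have square zero since $p$ is odd.
For $m=1$, the map $\theta_1$ is the Kummer isomorphism onto $\Hom(F^\times,\F_p)$, and $H^\bullet(F^\times,\F_p)$ is its exterior algebra since $\mu_p \not\subset F$.

Let $m \geq 2$ and assume the result for $m-1$.
We fix $N$ and only consider cohomology in degrees $\leq N$.
Twisting $E$ by $\Oc(\infty)$ changes the Chern classes by multiples of a class in $H^2(\Sigma,\F_p(1))$, so it preserves the $\theta_j$.
We may thus take $k$ as large as we wish.

Let $c \geq c_m$ and $\Xc=\Xc_{k,c}$.
By Proposition \ref{prop:BC} and \eqref{codim}, the stack $\Xc$ is smooth of dimension $dm(m-1)+2k$, and $H^i(\Xc)=H^i(\Bun_m^k)$.
Consider the proper maps
\begin{equation*}
\nu_\ell : \Div^\ell \times \Xc_{k-m\ell,c-\ell} \to \Xc, \qquad (D,E,\sigma) \mapsto (E(D),\sigma).
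\end{equation*}
Let $Z_{\geq \ell}$ be the image of $\nu_\ell$ and put $Z_\ell=Z_{\geq \ell} \setminus Z_{\geq \ell+1}$.
Over $Z_\ell$, the map $\nu_\ell$ is proper and bijective on geometric points.
So it identifies $Z_\ell$ with $\Div^\ell \times \Xc^\circ_{k-m\ell,c-\ell}$ (\cite[Lemma 12.5]{Sc}), which is smooth of codimension $2(m-1)\ell$.
For $\ell$ large, $Z_{\geq \ell}$ is the zero section, of codimension $2k-dm$.
Hence only the strata with $\ell \leq N$ matter.

Suppose $c \geq c_m+\ell$.
The evaluation map $\Div^\ell \times \Xc \to E|_D$ is a torsor under $\BC(E(-D))$, so it is smooth.
The source of $\nu_\ell$ is the preimage of the zero section.
By smooth base change,
\begin{equation} \label{nu}
\nu_\ell^!\one=\omega_{\Div^\ell} \otimes L_\ell^{-1}[-2m\ell].
\end{equation}
Write $H_{Z_\ell}^\bullet$ for the cohomology of $\Xc \setminus Z_{\geq \ell+1}$ with support in $Z_\ell$.
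Poincaré duality on $\Div^\ell$ and Lemmas \ref{lemm:sym} and \ref{lemm:open} give
\begin{equation} \label{stratum}
H^i_{Z_\ell} \simeq \textstyle\bigwedge^\ell \Theta_m \otimes H^{i-(2m-1)\ell}(\Bun_{m-1}^{k-m\ell}).
\end{equation}

We claim that $H^i_{Z_{\geq \ell}}(\Xc) \to H^i_{Z_\ell}$ is surjective if $c \geq c_m+\ell$ and $k$ is large.
For $\ell=0$, the target is $H^i(\Bun_{m-1}^k)$.
By induction this algebra is generated by $\Theta_1,\dots,\Theta_{m-1}$, and these classes extend to $\Xc$ by the Whitney formula.
For $\ell \geq 1$, put $\Xc'=\Xc_{k-m,c-1}$, with strata $Z'_\ell$.
The trace $\nu_{1*}\nu_1^!\one \to \one$ gives a map
\begin{equation} \label{trace}
H^i_{\Sigma \times Z'_{\geq \ell-1}}(\Sigma \times \Xc',\nu_1^!\one)=\Theta_m \otimes H^{i-2m+1}_{Z'_{\geq \ell-1}}(\Xc') \to H^i_{Z_{\geq \ell}}(\Xc).
\end{equation}
Over $Z_\ell$, the map $\nu_1$ is the addition $\Sigma \times \Div^{\ell-1} \to \Div^\ell$ times an identity.
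So the induced map $\Theta_m \otimes H^{i-2m+1}_{Z'_{\ell-1}} \to H^i_{Z_\ell}$ comes from the dual of pullback along addition.
It is surjective by Lemma \ref{lemm:sym}, and the claim follows by induction on $\ell$.

Now take $c=c_m+N$.
By the claim and \eqref{stratum}, the Poincaré series of $\Bun_m^k$ is $(1+t^{2m-1})^d$ times that of $\Bun_{m-1}^k$.
The argument also shows, by descending induction on the strata, that \eqref{trace} is surjective for $\ell=1$.
The isomorphism \eqref{nu} for $\ell=1$ is given by the Thom class of $E|_x$, which restricts to its top Chern class.
By the projection formula, the composite of \eqref{trace} with the map to $H^i(\Xc)$ therefore has image in the ideal generated by $\theta_m(\Theta_m)$.
Here we use that all classes on $\Sigma \times \Xc'$ come from $\Sigma \times \Xc$, as both stacks are acyclic over the same open substack of $\Sigma \times \Bun_m^k$.
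So the $\Theta_j$ generate $H^\bullet(\Bun_m^k)$, and we conclude by comparing dimensions.
\end{proof}

\section{Drinfeld's space} \label{sec:drinfeld}

From now on, the cohomology of a variety over $F$, or of its stack quotient by a $p$-adic group, means geometric étale cohomology with its action of $\Gal$.
The Poincaré polynomial of $G_a$ is $g_0=1$ for $a=0$, and for $1 \leq a<e$ it is
\begin{equation*}
g_a(t)=(1+t)\prod_{j=1}^a (1+t^{2j-1})^d.
\end{equation*}
For $1 \leq a \leq n$, let $K_a^\bullet$ be the $\F_p$-cohomology of $[(\Ab^a \setminus \{0\})/G_a]$ relative to $[b/G_{a-1}]$.

\begin{lemm} \label{lemm:K}
There is an exact sequence of graded Galois modules
\begin{equation*}
0 \to \Theta_a H^\bullet(G_a) \to K_a^\bullet \to H^{\bullet-2a+1}(G_a)(-a) \to 0.
\end{equation*}
Its lowest term $K_a^{2a-1}$ is the universal extension of $\F_p(-a)$ by $\Theta_a$.
Each $K_a^i$ is generated as a Galois module by its weight $a$ part.
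\end{lemm}

\begin{proof}
The Gysin sequence of the origin breaks up for weight reasons.
It presents $H^\bullet([(\Ab^a \setminus \{0\})/G_a])$ as an extension of $H^{\bullet-2a+1}(G_a)(-a)$ by $H^\bullet(G_a)$, compatibly with multiplication by $H^\bullet(G_a)$.
In degree $2a-1$, the class of this extension is the component of the Euler class in $H^1(F,\F_p(a)) \otimes H^{2a-1}(G_a)$.
This may be computed over $\Sigma$, where the local system attached to a Galois module has that module as its monodromy representation.
So the class is $\theta_a$.
Passing to the kernel of restriction to $G_{a-1}$ and using Proposition \ref{prop:chern}, we obtain the first two assertions.
Finally, $K_a^\bullet$ is a quotient of $H^\bullet(G_a) \otimes K_a^{2a-1}$, and a universal extension has no non-zero quotient of weight $0$.
\end{proof}

We recall a resolution in the style of \cite{SS,CDHN}, with coefficients in $R=\Z/p^r$.
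For $0 \leq a \leq n$, let $\pi_a$ be the representation parabolically induced from the representation $\one \boxtimes \St$ of $G_a \times G_{n-a}$.
Its elements are the locally constant functions on flags $W_a \subset \dots \subset W_{n-1} \subset F^n$, where $\dim W_i=i$, modulo sums of functions independent of some $W_i$ with $a<i<n$.
Pullback of functions gives a complex
\begin{equation*}
0 \to \pi_n \to \pi_{n-1} \to \dots \to \pi_0 \to 0.
\end{equation*}
By \eqref{ses} it is exact, and the image of $\pi_{a+1}$ in $\pi_a$ is $v_a$.

Let $\Pb$ be the projective space of lines in $F^n$, and $j : \Omega \to \Pb$ the complement of the rational hyperplanes.
For a point $x$ of $\Pb$, let $W_x$ be the smallest rational subspace containing it.
For $a \geq 1$, let $\Jc_a$ be the quotient of the constant sheaf $\pi_a$ on $\Pb$ whose stalk at $x$ is obtained by restricting functions to the flags with $W_a \supseteq W_x$.
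It is the direct image of the sheaf with fibres $\St(F^n/W_a)$ on the profinite family of the $\Pb(W_a)$.
If $W_x \neq F^n$, the stalks form the above exact complex for $F^n/W_x$.
So we have a resolution
\begin{equation} \label{res}
0 \to j_!R \to \Jc_n \to \dots \to \Jc_1 \to 0.
\end{equation}

Put $\Cc=\RG_c(\Omega,R)=\RG(\Pb,j_!R)$, a complex of smooth representations of $G \times \Gal$.
We have $H^\bullet(\Pb,\Jc_a)=\pi_a \otimes H^\bullet(\Pb^{a-1})$.
The row of degree $2i$ in the resulting spectral sequence is $(\pi_n \to \dots \to \pi_{i+1})(-i)$.
We recover the known formula (\cite{CDHN})
\begin{equation*}
H^{n-1+i}(\Cc)=v_i(-i), \qquad 0 \leq i \leq n-1,
\end{equation*}
the other groups being zero.
As in \cite{Dat}, the generalised eigenspaces of $\gamma$ then give a splitting in $D(G)$
\begin{equation} \label{split}
\Cc \simeq \bigoplus_{i=0}^{n-1} v_i[1-n-i].
\end{equation}

\begin{theo} \label{theo:St}
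Let $R=\F_p$ and let $s_m(t)$ be the Poincaré series of $H^\bullet(G_m,\St)$, so that $s_0=1$ and $s_1=g_1$.
For $2 \leq n<e$,
\begin{equation*}
s_n=\sum_{a=1}^n t^{1-a}(g_a-g_{a-1})\,s_{n-a}.
\end{equation*}
Equivalently, modulo $z^e$,
\begin{equation*}
\sum_{m \geq 0} s_m\,(tz)^m=\frac{1+tz}{1-t\sum_{a \geq 1}(g_a-g_{a-1})z^a}.
\end{equation*}
In particular, $H^i(G_n,\St)=0$ for $i<n-1$, and $U_{n-1} \coloneqq H^{n-1}(G_n,\St)$ has dimension $u_{n-1}$.
\end{theo}

\begin{proof}
Let $\mathcal{H}^\bullet$ be the cohomology of $[(\Ab^n \setminus \{0\})/G]$ with coefficients in the pullback of $j_!\F_p$.
It is computed by the cone of the first Chern class
\begin{equation} \label{cone}
\RG(G,\Cc)(-1)[-2] \to \RG(G,\Cc).
\end{equation}
So its weight $0$ part is $H^{\bullet-n+1}(G,\St)$.

On the other hand, $b$ lies on a rational hyperplane, so our sheaf has zero stalk at $b$.
Thus $\mathcal{H}^\bullet$ is also its cohomology relative to $[b/G_{n-1}]$, and we compute this with \eqref{res}.
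By Shapiro's lemma, the absolute cohomology of the pullback of $\Jc_a$ is
\begin{equation*}
H^\bullet([(\Ab^a \setminus \{0\})/G_a]) \otimes H^\bullet(G_{n-a},\St).
\end{equation*}
Here the Gysin sequence reduces the removal of the unipotent radical and the Künneth formula to the same statements for group cohomology.
The stalk of $\Jc_a$ at $b$ is the representation $\pi_{a-1}$ of $G_{n-1}$, with cohomology $H^\bullet(G_{a-1}) \otimes H^\bullet(G_{n-a},\St)$.
We obtain a spectral sequence of Galois modules converging to $\mathcal{H}^\bullet$, whose columns are
\begin{equation} \label{columns}
K_a^\bullet \otimes H^\bullet(G_{n-a},\St)[a-n], \qquad 1 \leq a \leq n.
\end{equation}
By Lemma \ref{lemm:K}, the column $a$ is generated by its weight $a$ part, and this weight occurs in no other column.
So all the differentials vanish.
Comparing the weight $0$ parts gives the recursion.
The last assertion follows, since $g_a-g_{a-1}$ begins with $h_at^{2a-1}$.
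\end{proof}

\section{Extensions}

In this section $R=\F_p$.
The next lemma is an instance of the geometrical lemma (compare \cite{He2}), combined with Proposition \ref{prop:ss}.

\begin{lemm} \label{lemm:ind}
Let $K,L \subseteq \Delta$.
If $L \not\subseteq K$, then $\RHom_G(i_K,i_L)=0$.
If $L \subseteq K$, then restriction to the constant functions gives $\RHom_G(i_K,i_L) \iso \RG(G,i_L)$.
\end{lemm}

\begin{proof}
We have $\RHom_G(i_K,i_L)=\RHom_{P_L}(i_K,\one)$, and we filter $i_K$ by the orbits of $P_L$ on $G/P_K$.
There is a fixed point exactly when $L \subseteq K$.
It is then unique, and evaluation at it is a retraction of $\one \to i_K$.
So it suffices to show that the other orbits contribute nothing.

Such an orbit is $P_L/H$ with $H=P_L \cap wP_Kw^{-1} \neq P_L$, for a permutation $w$.
If $f$ is the map $BH \to BP_L$, then $C_c^\infty(P_L/H)=f_!\one$.
The contribution is thus
\begin{equation*}
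\RG(H,f^!\one)=\RG(H,\omega_{BH} \otimes \omega_{BP_L}^{-1}).
\end{equation*}
Up to a shift, the coefficient is $\eta^{\pm 1}$ of the determinant on $\Lie P_L/\Lie H$.
The roots occurring in this quotient belong to the unipotent radical opposite to $wP_Kw^{-1}$.
So their sum is non-zero and no two of them are opposite.
Write the Levi factor of $H$ as $\prod_i G_{m_i}$.
The character is then $\boxtimes_i (\eta^{a_i} \circ \det)$ with $|a_i| \leq n-m_i$, and some $a_i$ is non-zero.
Its cohomology vanishes by Proposition \ref{prop:ss}.
\end{proof}

\begin{theo} \label{theo:Ext}
Assume $n<e$.
For $I,J \subseteq \Delta$,
\begin{equation*}
\RHom_G(\St_I,\St_J) \simeq \RG(G,\St_{\Delta \setminus (I \setminus J)})[-|J \setminus I|].
\end{equation*}
This complex has no cohomology in degrees $<|I \setminus J|+|J \setminus I|$.
In that degree its cohomology is $\bigotimes_c U_{|c|}$, where $c$ runs over the maximal intervals of $I \setminus J$.
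\end{theo}

\begin{proof}
Resolve $\St_I$ by \eqref{tits} and apply $\RHom_G(-,i_L)$.
By Lemma \ref{lemm:ind}, the non-zero terms are those with $K \supseteq I \cup L$, and the maps between them are isomorphisms.
So $\RHom_G(\St_I,i_L)=0$ unless $I \cup L=\Delta$.
In that case, the map $\St_I \to \one[|\Delta \setminus I|]$ given by \eqref{tits} identifies it with $\RG(G,i_L)[-|\Delta \setminus I|]$.
Now resolve $\St_J$, and put $J'=J \cup (\Delta \setminus I)$.
The terms $i_L$ with $L \supseteq J'$ form a quotient complex, which is $\St_{J'}[|J' \setminus J|]$.
This gives the first assertion.

It remains to treat $\RG(G,\St_J)$ for any $J$, which we do by induction on $n$ and then on $|J|$.
The case $J=\emptyset$ is Theorem \ref{theo:St}.
If $a \in J$, then $H^i(G,\St_{J \setminus \{a\}})=0$ for $i \leq |\Delta \setminus J|$.
In these degrees \eqref{ses} therefore gives
\begin{equation} \label{low}
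H^i(G,\St_J) \iso H^i(G_a \times G_{n-a},\St_{J_1} \boxtimes \St_{J_2}),
\end{equation}
and we conclude by the Künneth formula.
\end{proof}

\section{The Galois action} \label{sec:main}

For $R=\F_p$, put $\Vb_n=H^{2n-2}(G,\Cc)$, and let $\Vb_1=\F_p$.
By \eqref{split} and \eqref{low}, it is an object of $\MT_n$ with
\begin{equation} \label{grV}
(\gr_i \Vb_n)(i)=H^{n-1-i}(G,v_i) \iso H^{n-1-i}(G,\pi_i)=U_{n-1-i}.
\end{equation}

\begin{prop} \label{prop:V}
The map $\partial_i$ of $\Vb_n$ is bijective for $i<n-1$.
Consequently $\Vb_n$ is a faithful $\Lambda_n$-module, isomorphic to $Q_{n-1}$.
\end{prop}

\begin{proof}
By Theorem \ref{theo:Ext}, $\RG(G,\Cc)$ starts in degree $2n-2$.
So \eqref{cone} gives $\Vb_n=\mathcal{H}^{2n-2}$.
The spectral sequence \eqref{columns} degenerates, hence $\Vb_n$ has a filtration with graded pieces
\begin{equation*}
K_a^{2a-1} \otimes U_{n-1-a}, \qquad 1 \leq a \leq n-1.
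\end{equation*}
On each of them $\partial_0$ is bijective by Lemma \ref{lemm:K}.
Since $T_0$ and $\gr_0$ are exact, $\partial_0$ is bijective on $\Vb_n$.

The other $\partial_i$ will follow by induction once we show that $\Vb_n/\gr_0\Vb_n \simeq \Vb_{n-1}(-1)$.
We use primes for the objects attached to $G_{n-1}$.
Let $\Omega^+ \supset \Omega$ be the complement of the rational hyperplanes through $b$.
Projection from $b$ makes it a line bundle over $\Omega'$.
We get a $G_{n-1} \times \Gal$-equivariant map
\begin{equation*}
\Cc \to \RG_c(\Omega^+)=\Cc'(-1)[-2],
\end{equation*}
and hence a map $\Vb_n \to \Vb_{n-1}(-1)$.

Restricting functions to the flags with $b \in W_a$ maps \eqref{res} to the analogous resolution for $\Omega^+$.
So in weight $i \geq 1$, the map $v_i \to v'_{i-1}$ on cohomology is induced by the restriction $\pi_i \to \pi'_{i-1}$, up to a non-zero scalar.
By Shapiro's lemma, the latter induces the identity of $U_{n-1-i}$ in degree $n-1-i$.
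By \eqref{grV}, our map is an isomorphism in all weights $i \geq 1$.

The last assertion follows from Lemma \ref{lemm:MT} and its proof, since $T_{n-1}=0$.
\end{proof}

\begin{theo} \label{theo:main}
Assume $n<[F(\mu_p):F]$ and let $R=\Z/p^r$.
The action of $\Gal$ on $\Cc=\RG_c(\Omega,R)$ induces an isomorphism of $R$-algebras
\begin{equation*}
\Lambda_n \iso \Ec \coloneqq \End_{D(G)}(\Cc).
\end{equation*}
The splitting \eqref{split} identifies $\Ec$ with $\bigoplus_{i \leq j} \Ext_G^{j-i}(v_j,v_i)$ under the Yoneda product, and $\Ext_G^{j-i}(v_j,v_i)$ is free of rank $u_{j-i}$.
\end{theo}

\begin{proof}
We indicate the coefficient ring by a subscript.
As the $v_i$ are free,
\begin{equation*}
\RHom_{R[G]}(\Cc_R,\Cc_{\F_p})=\RHom_{\F_p[G]}(\Cc_{\F_p},\Cc_{\F_p}).
\end{equation*}
By Theorem \ref{theo:Ext} and \eqref{split}, this complex has no cohomology in negative degrees, and $\Ec_{\F_p}$ has dimension $\sum_{i \leq j} u_{j-i}$.
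Filter the second argument $\Cc_R$ by powers of $p$.
Using Lemma \ref{lemm:MT}, we see that the length of $\Ec_R$ is at most that of $\Lambda_{n,R}$.
We also see that $p^{r-1} : \F_p \to R$ induces an injection $\Ec_{\F_p} \to \Ec_R$.

The homomorphism $\Gal \to \Ec_R^\times$ has finite image.
It is therefore continuous, as $\Gal$ is topologically finitely generated (\cite{NS}).
The truncations of $\Cc$ give a filtration of the left module $\Ec_R$ on whose graded pieces $\Gal$ acts by the $\varepsilon^{-i}$.
So $\Ec_R$ lies in $\MT_n$, and we obtain a map $\Lambda_{n,R} \to \Ec_R$.

For $R=\F_p$ this map is injective, because the faithful action of $\Lambda_n$ on $\Vb_n=\Hom_{D(G)}(\one,\Cc[2n-2])$ factors through it.
In general, $\Lambda_{n,R}$ is free with reduction $\Lambda_{n,\F_p}$.
On its $p$-torsion our map is the injective composite $\Lambda_{n,\F_p} \to \Ec_{\F_p} \to \Ec_R$.
So it is injective, and it is bijective by comparison of lengths.

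The description of $\Ec$ follows from \eqref{split}.
Its summands are free, and their ranks are those found modulo $p$.
\end{proof}

The isomorphisms are compatible as $r$ varies, so they pass to the limit over $\Z_p$.

\section{Deformations and \texorpdfstring{$\Lc$}{L}-invariants}

Let $A$ be a finite commutative local $R$-algebra.
An \emph{$\Lc$-invariant} over $A$ is a family of $R$-linear maps
\begin{equation*}
\lambda_{ij} : \Ext_G^{j-i}(v_j,v_i) \to A, \qquad 0 \leq i<j \leq n-1,
\end{equation*}
such that $\lambda_{ik}(xy)=\lambda_{ij}(x)\lambda_{jk}(y)$ for the Yoneda product.
This is modelled on the Breuil--Schraen $\Lc$-invariants of the locally analytic theory (\cite{Sch,Qi}).
Two families are \emph{equivalent} if $\lambda'_{ij}=t_it_j^{-1}\lambda_{ij}$ for some $t_0,\dots,t_{n-1} \in A^\times$.

\begin{coro} \label{coro:def}
There is a bijection, functorial in $A$, between the equivalence classes of $\Lc$-invariants over $A$ and the isomorphism classes of continuous $A[\Gal]$-modules having an increasing filtration with graded pieces $A,A(-1),\dots,A(1-n)$.
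In particular, it matches the lifts of such a representation with the lifts of its $\Lc$-invariant.
\end{coro}

\begin{proof}
By Theorem \ref{theo:main}, such a Galois module is the same as an $\Ec \otimes_R A$-module in which each idempotent $\mathrm{id}_{v_i}$ cuts out a free $A$-module of rank one.
After a choice of bases, the matrix coefficients form an $\Lc$-invariant, and conversely.
Changing the bases gives the equivalence relation.
\end{proof}

Now let $A$ be a finite field, and extend all scalars to $A$.
Let $\rho$ be as in Corollary \ref{coro:def}, with $\Lc$-invariant $\lambda$.
We call $\rho$ \emph{maximally non-split} if its subquotients in two consecutive weights are all non-split, that is, if every $\lambda_{i,i+1}$ is non-zero.
Then $\Lc(\rho)=\ker \lambda_{0,n-1}$ is a hyperplane in $\Ext_G^{n-1}(\one,\St)$.
Following the construction of \cite{Sch}, we put
\begin{equation*}
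\Pi(\rho)=\operatorname{cone}\bigl(\Lc(\rho) \otimes \one[1-n] \to \St\bigr) \in D(G).
\end{equation*}

\begin{coro} \label{coro:Pi}
Two maximally non-split representations $\rho$ and $\rho'$ are isomorphic if and only if $\Pi(\rho) \simeq \Pi(\rho')$.
\end{coro}

\begin{proof}
The complex $\Pi(\rho)$ determines $\Lc(\rho)$ as the image of its extension class, since $\End_G(\St)=A$.
Suppose $\Lc(\rho)=\Lc(\rho')$, and choose $x_i \in \Ext^1_G(v_{i+1},v_i)$ with $\lambda_{i,i+1}(x_i)=1$.
The product $x_0 \cdots x_{n-2}$ is not in $\Lc(\rho')$.
After rescaling we may thus assume $\lambda'_{i,i+1}(x_i)=1$ for all $i$, and then $\lambda_{0,n-1}=\lambda'_{0,n-1}$.
Finally, $\lambda_{ij}(y)=\lambda_{0,n-1}(x_0 \cdots x_{i-1}\,y\,x_j \cdots x_{n-2})$, and likewise for $\lambda'$.
So $\lambda=\lambda'$.
\end{proof}

\section{The case of a uniformised variety}

Let $\bar G=\mathrm{PGL}_n(F)$, and let $\Gamma \subset \bar G$ be a torsion-free discrete cocompact subgroup, so that $\Gamma \backslash \Omega$ is a smooth proper variety over $F$.
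The Hochschild--Serre spectral sequence of the centre shows that the first non-zero extension group between $v_j$ and $v_i$ is the same for $G$ and for $\bar G$.
So Theorem \ref{theo:main} also holds in $D(\bar G)$.

\begin{coro} \label{coro:global}
Assume $n<e$.
There is an isomorphism
\begin{equation*}
H^{n-1}(\Gamma \backslash \Omega,R)^\vee \simeq \bigoplus_{i=0}^{n-1} \Ext^i_{\bar G}\bigl(v_i,C^\infty(\Gamma \backslash \bar G,R)\bigr)
\end{equation*}
which intertwines, through $\Lambda_n \iso \Ec$, the transposed Galois action with the Yoneda action.
In particular, the Galois submodules of the left-hand side are exactly the graded submodules of the right-hand side which are stable under all the $\Ext_{\bar G}^{j-i}(v_j,v_i)$.
\end{coro}

\begin{proof}
Since $\Omega$ is a $\Gamma$-torsor over a proper variety, $\RG(\Gamma \backslash \Omega,R)=R \otimes^{\mathrm{L}}_{R[\Gamma]} \Cc$.
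By Shapiro's lemma, the dual of this complex is $\RHom_{\bar G}(\Cc,C^\infty(\Gamma \backslash \bar G,R))$.
Take cohomology in degree $1-n$, and apply \eqref{split} and Theorem \ref{theo:main}.
\end{proof}

The Yoneda action of $\Ext^1$ on such groups is how automorphic $\Lc$-invariants are defined (\cite{Ge}).
Corollary \ref{coro:global} says that, together with their analogues in higher degree, they carry exactly the same information as the local Galois representation.

\end{document}
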